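\documentclass[a4paper]{amsart}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand\K{{\mathbb K}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\G{{\mathbb G}}
\newcommand\E{{\mathbb E}}
\newcommand\ee{{\mathbf e}}
\newcommand\ff{{\mathbf f}}
\newcommand\tq{{\tilde q}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title{Sporadic $q$-series identities are torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
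\begin{document}
\begin{abstract}
  A linear relation between values of $q$-hypergeometric series is sporadic
  if it does not come from a relation that holds for all values of their
  parameters; the Rogers--Ramanujan identities are the prototype. We prove
  that, for every finite family of Nahm sums of any rank, the parameter
  values at which sporadic relations occur form finitely many torsion cosets
  modulo powers of $q$. The coefficients of the relations may have arbitrary
  degree. With one parameter, there are thus only finitely many such values,
  each a root of unity times a rational power of $q$. We deduce a
  Siegel--Shidlovskii theorem for $q$-hypergeometric multisums: algebraically
  independent multisums take algebraically independent values at all
  multiplicatively independent points off a hypersurface. The proof combines
  a modular transformation, which turns a numerical weight into a free
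  parameter, with Pad\'e approximation.
\end{abstract}
\maketitle

Bartholdi~\cite{Ba} recasts a partition identity as a statement about the
value, at one point, of a solution of a system of $q$-difference equations.
When the identity reflects a relation between the solutions themselves, it
can be attacked by algebra. When it holds at that point only, as do those of
Rogers and Ramanujan, a further idea is needed. Theorem~\ref{thm:A} locates
the identities of this second kind for all $q$-hypergeometric series: they
are confined to finitely many torsion cosets. Theorem~\ref{thm:B} draws the
consequences for linear and algebraic independence.

\section{A teaser: the Rogers--Ramanujan function}\label{sec:teaser}
Put $\K=\bigcup_N\C(q^{1/N})$, $(z;q)_n=\prod_{0\le i<n}(1-zq^i)$ and
$(q)_n=(q;q)_n$. Partitions whose parts differ by at least two, with a
weight $t$ on each part, are counted by
\[
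 G(t)=\sum_{n\ge0}\frac{t^nq^{n^2}}{(q)_n},\qquad G(t)=G(qt)+qtG(q^2t).
\]
This equation accounts for all linear relations between the $G(q^nt)$ and
series not involving~$t$. Indeed, suppose that
$\sum_jt^j(a_jG(t)+b_jG(qt))$ is a polynomial in $t$, where the sum is
finite and $a_j,b_j\in\K$. The coefficient of $t^n$ gives, for $y=q^n$ and
all large $n$,
\[
 \sum_j(a_j+b_jq^{-j}y)\,q^{j^2}y^{-2j}\prod_{0\le i<j}(1-q^{-i}y)=0.
\]
This is then an identity in $y$, and its two lowest powers of $y$ force
$a_j=b_j=0$ for the largest~$j$.

Nevertheless $G(1)$ equals $\Pi=1/\bigl((q;q^5)_\infty(q^4;q^5)_\infty\bigr)$.
At which other $t_0$ are $G(t_0)$, $G(qt_0)$ and $\Pi$ linearly dependent
over $\K$? No comparison of finitely many coefficients excludes a given
$t_0$, because the degree of the relation is not bounded. We shall see that
there are only finitely many such $t_0$ up to integral powers of $q$, and
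that each is a root of unity times a rational power of $q$.

Here is why $t_0=2$ is impossible. Write $\ee(x)=\exp(2\pi ix)$. The
substitution $s\mapsto-1/s$ relates the values of $G$ at $t=2$, $q=\ee(-1/s)$
to its values at $t=2^s$, $q=\ee(s)$. A relation between the former gives a
relation between the latter, whose coefficients are holomorphic and of
exponential type in a right half-plane. But $2^s$ and $\ee(s)$ are
algebraically independent, so $2^s$ behaves like a free parameter, and Pad\'e
approximation shows that the relation must hold for all $t$. If $t_0$ is a
root of unity, then $t_0^s$ is a rational power of $\ee(s)$ and this argument
may fail. It does so only when that power annihilates one fixed polynomial,
which leaves finitely many cases.

\section{Main results}\label{sec:main}
Let $A$ be a symmetric $r\times r$ matrix with entries in $\N=\{0,1,\dots\}$
and positive diagonal. Its \emph{Nahm sum} is the entire function of
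$x=(x_1,\dots,x_r)$
\[
 f_A(x;q)=\sum_{n\in\N^r}\frac{q^{n^\top An/2}\,x^n}{(q)_{n_1}\cdots(q)_{n_r}}.
\]
A product of Nahm sums is the Nahm sum of a block-diagonal matrix, and $r=0$
gives the constant~$1$. Fix parameters $t=(t_1,\dots,t_k)$. A
\emph{monomial} is an expression $\zeta q^at^v$ with $\zeta$ a root of
unity, $a\in\Q$ and $v\in\Z^k$. A \emph{family} $\ff$ is a finite list of
Nahm sums whose arguments are monomials. The sums \emph{contiguous} to $\ff$
are obtained from its members by multiplying their arguments, independently,
by integral powers of $q$. Let $\delta$ be the dimension of their span over
$\K(t)$.

Let $\G\subset\K^\times$ be the group of elements that are finite and nonzero
at $q=1$, where all $q^{1/N}$ take the value $1$. It contains every $cq^a$
with $c\in\C^\times$, and every nonzero polynomial with nonnegative
coefficients. A \emph{point} is an element $t_0\in\G^k$. Let $d(t_0)$ be the
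dimension over $\K$ of the span of the values at $t_0$ of all contiguous
sums. It depends only on the class of $t_0$ in $\E^k$, where
\[
 \E=\G/q^\Z.
\]
The torsion elements of $\E$ are the $\zeta q^a$. A point is
\emph{independent} if $t_0^\ell\ne1$ in $\E$ for all nonzero $\ell\in\Z^k$.
A \emph{torsion coset} is the image of a map $\E^{k'}\to\E^k$ given by
monomials; for $k'=0$ it is a torsion point.

\begin{maintheorem}\label{thm:A}
Let $\ff$ be a family.
\begin{enumerate}
\item The dimension $\delta$ is finite, and $d(t_0)\le\delta$ at every point.
  If $d(t_0)=\delta$, then every linear relation over $\K$ between values of
  contiguous sums at $t_0$ is the specialization of a linear relation over
  $\K(t)$ between contiguous sums.
\item At every independent point, $d(t_0)=\delta$.
\item For every integer $e$, the set $\{t_0\in\E^k:d(t_0)\le e\}$ is a finite
  union of torsion cosets.
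\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:A} is proved in~\S\ref{ss:proofA}. Call $t_0$
\emph{sporadic} if $d(t_0)<\delta$. By~(2) and~(3), the sporadic points fill
finitely many proper torsion cosets. Restricting $\ff$ to one of these gives
a family with fewer parameters, to which the theorem applies again. Hence
there is a finite list of torsion cosets such that every linear relation, at
every point, is a specialization of a relation that holds identically on one
of them.

Nahm sums are more general than they look. A \emph{multisum} is a series
\begin{equation}\label{eq:multisum}
 \sum_{n\in\N^p}q^{Q(n)}\,y_1^{n_1}\cdots y_p^{n_p}
 \prod_j(z_j;q^{d_j})_{L_j(n)}^{\pm1}
\end{equation}
with the following data. The $y_i$ and $z_j$ are monomials and the $d_j$ are
positive integers. Each $L_j$ is $\infty$ or an affine form with coefficients
in $\N$. The rational quadratic form $Q$ either has nonnegative coefficients
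or is positive on $\R_{\ge0}^p\setminus\{0\}$. A monomial not involving $t$
must have a positive exponent of $q$ if it is a $z_j$, or if it is a $y_i$
and $n_i^2$ is absent from $Q$. We read~\eqref{eq:multisum} as a power series
in independent variables $y_i,z_j$, and continue it meromorphically before
substituting the monomials. The case $p=0$ gives infinite products. Basic
hypergeometric series, Andrews--Gordon sums and Lambert series are also of
this form.

\begin{maintheorem}\label{thm:B}
Let $G_1,\dots,G_m$ be multisums.
\begin{enumerate}
\item If they are algebraically independent over $\K(t)$, there is a nonzero
  $D\in\K[t]$ such that $G_1(t_0),\dots,G_m(t_0)$ are algebraically
  independent over $\K$ at every independent point with $D(t_0)\ne0$.
\item If $k=1$ and they are linearly independent over $\K(t)$, then
  $G_1(t_0),\dots,G_m(t_0)$ are defined and linearly independent over $\K$
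  for all $t_0\in\G$ outside a finite set and finitely many torsion classes
  $\zeta q^{a+\Z}$.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:B} is proved in~\S\ref{ss:proofB}, and
\S\ref{ss:languages} applies both theorems to weighted partition languages.

Automatic proofs of nonterminating identities usually rest on a free
parameter, in which one finds a recurrence~\cite{WZ,CHM}. Bartholdi's
certificates~\cite{Ba} use the largest part for this purpose, but his proofs
of the Rogers--Ramanujan identities and of a case of Primc's conjecture need
additional input. Primc's conjecture has since been proved in general by
Yao~\cite{Yao}, and the Kanade--Russell identities modulo nine by
Mizuno~\cite{Mi} and Xia~\cite{Xia}. The known restrictions on such
identities concern mainly the modularity of a single Nahm sum and come from
its asymptotics at roots of unity~\cite{Za,CGZ}; they have led to a
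classification in rank two~\cite{HB}. Theorem~\ref{thm:A} is of a different
kind. It fixes the quadratic forms, and treats at once all linear terms and
all linear combinations.

Its first two parts are modelled on the refinement of the
Siegel--Shidlovskii theorem by Andr\'e and Beukers~\cite{An,Be}, and on its
analogue for Mahler functions~\cite{AF}. For those functions every
nonsingular algebraic point is non-sporadic. The Rogers--Ramanujan identities
show that this fails for $q$-difference equations, and the results of this
type that we know of, such as~\cite{AMV}, concern restricted classes of
equations over number fields. Part~(3) is a statement of Manin--Mumford type,
and its proof uses Laurent's theorem~\cite{La}.

The auxiliary polynomials of~\S\ref{ss:pade} follow Siegel's method. The
transformation of~\S\ref{sec:modular} uses state integrals of Faddeev's
quantum dilogarithm~\cite{Fa}. Their relation to pairs of $q$-series comes
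from work of Garoufalidis, Kashaev, Wheeler and Zagier, and formulas of the
same type are known for the generalized $q$-hypergeometric equation and for
other examples; see~\cite{GK,GW,GRW}. We need one in every rank and with
growth estimates, so we include a proof.

\section{A modular transformation with parameters}\label{sec:modular}

\subsection{Contiguity operators}
Write $\epsilon_j$ for the standard basis vectors and $A_j$ for the columns
of $A$. Let $E_j$ be the substitution $x_j\mapsto qx_j$, and put
\[
 X_j=q^{A_{jj}/2}x_jE^{A_j},\qquad D_j=1-E_j-X_j.
\]
Comparing coefficients shows that $D_jf_A=0$ for all $j$. These equations
force the coefficient of $x^n$ to vanish when some $n_j<0$, so every Laurent
series that satisfies them is a multiple of $f_A$. The next lemma is the
usual counting argument for holonomic systems; compare~\cite{WZ}.

\begin{lemma}\label{lem:elim}
Let $0\ne u\in\Z^r$. In the algebra generated by the $x_j^{\pm1}$ and
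$E_j^{\pm1}$ over $\C[q^{\pm1/2}]$, the left ideal generated by the $D_j$
contains an operator $\sum_{i\ge0}l_i(x,q)E^{iu}$ with $l_0\ne0$.
\end{lemma}
\begin{proof}
Work over $\C(q^{1/2})$ and clear denominators at the end. Since $A$ is
symmetric, $E_i$ and $X_i$ commute with $E_j$ and $X_j$ for $i\ne j$. The
quotient by the ideal is therefore a tensor product of $r$ factors. In the
$j$th factor, the $(2n+1)^2$ elements $X_j^aE_j^b$ with $|a|,|b|\le n$ are
subject to the $(2n)^2$ independent relations $X_j^aE_j^bD_j$ with
$-n\le a,b<n$. So the elements $x^aE^b$ with $|a|,|b|\le n$ span a space of
dimension $O(n^r)$ in the quotient. For large $n$, the $(n+1)^{r+1}$ elements
$x^aE^{iu}$ with $0\le a_j,i\le n$ are thus linearly dependent. Multiply a
dependence on the left by a power of $E^{-u}$.
\end{proof}

\subsection{The state integral}
Throughout this section
\[
 \tau\in\mathcal S=\{\tau\ne0:|\arg\tau|<2\pi/3\},\qquad s=1/\tau,\qquad
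 q^a=\ee(as),\qquad\tq^a=\ee(-a\tau).
\]
Put $\kappa=\sqrt\tau/|\sqrt\tau|$ and $\varrho=2\pi|s|\Re\kappa\ge\pi|s|$.
Write each complex number as $\theta=\theta'+i\kappa\theta''$ with real
\emph{abscissa} $\theta'$ and real \emph{height} $\theta''$. The abscissa of
$1$ is $1$, and that of $\tau$ is $|\tau|$. Direct multiplication gives
\begin{equation}\label{eq:modulus}
 \log|\ee(s\theta v)|=-\varrho(\theta'v''+\theta''v')+O(|s\theta'v'|).
\end{equation}

We use Faddeev's quantum dilogarithm~\cite{Fa,FKV} in the normalization
\[
 \phi(\theta)=\exp\int_{\kappa^{-1}(\R+i\varepsilon)}
 \frac{\exp(y\theta)}{(1-\exp(-y))(1-\exp(-\tau y))}\,\frac{dy}y
 \qquad(-1-|\tau|<\theta'<0),
\]
with $\varepsilon>0$ small. It extends meromorphically to $\C\times\mathcal S$,
with poles at $\theta\in\N+\N\tau$ only, and satisfies
\begin{gather}
 \phi(\theta-1)=(1-\ee(s\theta))\phi(\theta),\qquad
 \phi(\theta-\tau)=(1-\ee(\theta))\phi(\theta),\label{eq:phi-shift}\\
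 \phi(\theta)=\frac{(q\,\ee(s\theta);q)_\infty}{(\ee(\theta);\tq)_\infty}
 \qquad\text{if }\Im s>0.\label{eq:phi-product}
\end{gather}
For bounded $\tau$, and $\theta'$ in a compact subset of $(-\infty,0)$, we have
\begin{equation}\label{eq:phi-bound}
 \log|\phi(\theta)|\le C|s|
 +\varrho\min(\theta'',0)\Bigl(\theta'+\frac{1+|\tau|}2\Bigr).
\end{equation}
To see this, suppose first that $\theta'$ stays away from the edges of the
strip of definition. On the contour,
$|\exp(y\theta)|=\exp(\theta'\Re y-\varepsilon\theta'')$ and
$|1-\exp(-\tau y)|^{-1}\le C|s|\min(1,|\exp(\tau y)|)$. The other factor of
the denominator obeys the same bound with $1$ in place of $\tau$ and $s$. So
the integral is $O(|s|)$ for $\theta''\ge0$. For $\theta''\le0$, replace
$\varepsilon$ by $-\varepsilon$. The pole at $y=0$ contributes
$-\pi is(\theta^2+(1+\tau)\theta)+O(|s|)$, and~\eqref{eq:modulus}
gives~\eqref{eq:phi-bound}. Points further left are reached by $O(|s|)$
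applications of the second equation in~\eqref{eq:phi-shift}, each of which
adds at most $C-\varrho|\tau|\min(\theta'',0)$ to $\log|\phi|$.

For $v,\theta\in\C^r$ put $x_j=\ee(sv_j)$, so that $E_j$ is the shift
$v\mapsto v+\epsilon_j$, and
\[
 W(\theta)=\ee\bigl(s\,v\cdot\theta+\tfrac s2\theta^\top A\theta\bigr)
 \prod_j\phi(\theta_j).
\]
If $\tau$ and $v'$ are bounded and the $\theta_j'$ are as
in~\eqref{eq:phi-bound}, then
\begin{equation}\label{eq:W}
 \log|W|\le C|s|-\varrho\,\theta'\cdot v''-\varrho\,\theta''\cdot(v'+A\theta')
 +\varrho\sum_j\min(\theta_j'',0)\Bigl(\theta_j'+\frac{1+|\tau|}2\Bigr).
\end{equation}
Consequently
\[
 I(v)=\int W(\theta)\,d\theta,\qquad\theta_j\in-\lambda+i\sqrt\tau\,\R,
\]
converges for small $\lambda>0$ at each point of the \emph{tube}
$0<v_j'<(1+|\tau|)/2$. It does not depend on $\lambda$, and is holomorphic
in $(v,\tau)$ there.

Let $Y_j$ be the shift $v\mapsto v+\tau\epsilon_j$, and put
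$Z_j=\ee(v_j+\tau A_{jj}/2)Y^{A_j}$. By~\eqref{eq:phi-shift},
\begin{equation}\label{eq:W-shift}
 ((1-E_j)W)(\theta)=(X_jW)(\theta-\epsilon_j),\qquad
 ((1-Y_j)W)(\theta)=(Z_jW)(\theta-\tau\epsilon_j).
\end{equation}

\subsection{Continuation beyond the tube}
\begin{proposition}\label{prop:cont}
For every $B\ge r$ there are a nonzero Laurent polynomial $P$ in $x$ and
$q^{1/2}$, and a constant $K$, such that $P\cdot I$ extends holomorphically to
\[
 \mathcal U=\{(v,\tau):|v|<B,\ \tau\in\mathcal S,\ |\tau|<B\}
\]
and has modulus at most $\exp(K|s|)$ there.
\end{proposition}
\begin{proof}
Fix $\lambda$ so small that the integral converges on a ball
$\mathcal U_0\subset\mathcal U$. Below, $|\tau|<B$, and $C$ denotes constants
depending only on $A$, $B$ and $\lambda$.

\emph{Cutting the contour.} Let $H>0$, and let $m_1,\dots,m_r$ be positive
integers to be chosen later. Cut the $j$th line into an upper and a lower ray
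at $c_j=-\lambda+i\sqrt\tau Hm_j$, and let $\Gamma_j$ be the segment from
$c_j-1$ to $c_j$. Take $u\in\{\pm1\}^r$ and $J\subseteq\{1,\dots,r\}$, and
fix $\theta_j\in\Gamma_j$ for $j\in J$. Let $I_{u,J}(v)$ be the integral of
$W$ over the other variables, along the upper ray if $u_j=1$ and the lower
ray otherwise. Then $I=\sum_uI_{u,\emptyset}$ on $\mathcal U_0$.
By~\eqref{eq:W} there is $C_0$ such that the integrand of $I_{u,J}$ decays
at least like $\exp(-\varrho|\theta_j''|)$ on each ray, as soon as
$u_jv_j'\ge C_0$ for all $j\notin J$.

Call $v$ \emph{deep} if all $u_jv_j'$ are sufficiently large. For deep $v$
and $j\notin J$, equation~\eqref{eq:W-shift} and Cauchy's theorem give
\[
 D_jI_{u,J}=\pm\int_{\Gamma_j}X_jI_{u,J\cup\{j\}}\,d\theta_j.
\]
For $i\in J$, the operator $E_i$ multiplies $I_{u,J}$ by $z_i=\ee(s\theta_i)$.
So the $D_j$ with $j\notin J$ act as the contiguity operators of a principal
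submatrix of $A$, with $x_j$ replaced by $x_j\prod_{i\in J}z_i^{A_{ij}}$.
Apply Lemma~\ref{lem:elim} to them, in the direction $(u_j)_{j\notin J}$.
After division by a nonzero Laurent polynomial in $x$, $q^{1/2}$ and the
$z_i$, it expresses any integer shift of $I_{u,J}$ through deeper shifts of
$I_{u,J}$ and integrals over $\Gamma_j$ of shifts of $I_{u,J\cup\{j\}}$.
Iterate, first in the depth and then in $J$. We obtain, for deep $v$, a finite
sum
\begin{equation}\label{eq:reg}
 I_{u,\emptyset}(v)=\sum_\nu\int_{\prod_{j\in J_\nu}\Gamma_j}
 \frac{g_\nu}{\Pi_\nu}\,I_{u,J_\nu}(v+a_\nu)\,d\theta_{J_\nu}.
\end{equation}
Here $g_\nu$ and $\Pi_\nu\ne0$ are Laurent polynomials in $x$, $q^{1/2}$ and
the $z_j$ with $j\in J_\nu$. They and the integer vectors $a_\nu$ do not
depend on $H$ or the $m_j$. We iterate until $u_ja_{\nu,j}\ge C_0+4B$ for all
$j\notin J_\nu$. Then all ray integrals on the right converge whenever all
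$u_jv_j'>-4B$, a region which contains $\mathcal U$.

\emph{Avoiding the denominators.} Give $z_j$ the weight $m_j$, and choose the
$m_j$ so that each $\Pi_\nu$, for each $u$, has a single $z$-monomial of least
weight. Let $P_0(x,q)$ be the product of the coefficients of these monomials.
Put $h=\varrho|\sqrt\tau|H$. On $\Gamma_j$ we have $\log|z_j|=-hm_j+O(|s|)$,
and on $\mathcal U$ each $\log|x_j|$ is $O(|s|)$. Therefore, at a point of
$\mathcal U$ where $P_0\ne0$, the condition
\[
 h\ge h_0:=C|s|+\log^+(1/|P_0|)
\]
makes the term of least weight in each $\Pi_\nu$ at least twice as large as
the sum of the others. In particular $|\Pi_\nu|\ge\exp(-Ch)$ on the
segments. Let $I^H$ be the sum over $u$ of the right sides
of~\eqref{eq:reg}. For $h\ge h_0$, estimate~\eqref{eq:W} gives
$|I^H|\le\exp(Ch)$.

\emph{Gluing.} For the same reason, the right side of~\eqref{eq:reg} is
holomorphic near any compact subset of $\{P_0\ne0,\ \text{all }u_jv_j'>-4B\}$,
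once $H$ is large. Shrink $\mathcal U_0$ so that $P_0\neq0$ on its closure.
We can join $\mathcal U_0$ to a deep point by a path in this set along which
$I_{u,\emptyset}$ converges. Hence~\eqref{eq:reg} holds on $\mathcal U_0$, and
$I^H=I$ there for all large $H$. The set $\mathcal U\cap\{P_0\ne0\}$ is
connected. So the $I^H$ with $H$ large agree on each of its compact subsets,
and continue $I$ to all of it.

At a fixed point, $I^H$ is real analytic in $H$ for $h\ge h_0$ and constant
for large $H$; so it is constant. Taking $h=h_0$ gives
$|I|\le\exp(C|s|)\max(1,|P_0|^{-C})$. By Riemann's extension theorem, a
sufficiently high power of $P_0$ serves as $P$.
\end{proof}

Letting $B$ grow, we see that $I$ is meromorphic on $\C^r\times\mathcal S$.
It satisfies
\begin{equation}\label{eq:I-shift}
 (E_j+X_j)I=I,\qquad(Y_j+Z_j)I=I.
\end{equation}
Indeed, for $v_j'$ near $(1+|\tau|)/4$, we can integrate~\eqref{eq:W-shift}
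and move the contour without leaving the region of convergence. This gives
the first equation when $|\tau|$ is large and the second when $|\tau|$ is
small. Both then hold everywhere by analytic continuation.

\subsection{The transformation formula}
For $S\subseteq\{1,\dots,r\}$ put $Z_S=\prod_{j\in S}Z_j\prod_{j\notin S}Y_j$.
Factors with different indices commute.

\begin{proposition}\label{prop:formula}
There are real numbers $C_{n,S}$, only finitely many of them nonzero, such
that for all sufficiently small $\tau\in\mathcal S$ with $\Im s>0$,
\begin{equation}\label{eq:formula}
 \frac{(q;q)_\infty^r}{(\tq;\tq)_\infty^r}\,f_A(\ee(sv);q)
 =\sum_{n\in\Z^r}\sum_SC_{n,S}\,f_A(\tq^{-n}\ee(v);\tq)\,(Z_SI)(v+n\tau).
\end{equation}
\end{proposition}
\begin{proof}
The function $g(v)=f_A(\ee(v);\tq)$ satisfies the transpose of the second
equation in~\eqref{eq:I-shift}, namely
\begin{equation}\label{eq:adjoint}
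 g(v)=g(v-\tau\epsilon_j)+\ee(v_j-\tau A_{jj}/2)\,g(v-\tau A_j).
\end{equation}
Let $c_{n,S}\colon[0,1]^r\to\R^r$ be the affine cube
$\xi\mapsto n+\sum_{j\in S}\xi_jA_j+\sum_{j\notin S}\xi_j\epsilon_j$. For
generic $v$, give it the weight $g(v+n\tau)(Z_SI)(v+n\tau)$.

The resulting locally finite chain is a cycle. To check this, fix $j$ and the
choice of factors with index different from $j$; let $Z'$ be their product.
The $(r-1)$-cube based at $n$ and spanned by the corresponding vectors is the
face $\xi_j=0$ of two cubes and the face $\xi_j=1$ of two cubes. The first
two have total weight $g(v+n\tau)(Z'I)(v+n\tau)$ by~\eqref{eq:I-shift}. The
last two have the same total weight by~\eqref{eq:adjoint}.

Fix a smooth compactly supported $r$-form $\Omega$ on $\R^r$ with integral
$1$, and put $C_{n,S}=\int_{c_{n,S}}\Omega$. The right side
$\Phi(v)$ of~\eqref{eq:formula} is then the integral of $\Omega$ over the
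cycle. Replacing $v$ by $v+\tau\epsilon_j$ amounts to translating $\Omega$,
which changes it by the differential of a compactly supported form. So $\Phi$
is $\tau$-periodic in each variable. For small $\tau$ it is holomorphic on
$|v_j'-\frac14|<\frac18$, hence everywhere, and it is a Laurent series in
$x$. Moreover $D_j\Phi=0$, because $D_jI=0$, because $g$ and the
coefficients of the $Z_S$ are $1$-periodic, and because $x$ is
$\tau$-periodic. Thus $\Phi$ is a multiple of $f_A(x;q)$.

To find the multiple, fix $\tau$, take all $v_j'=\frac14$, and let all
heights $v_j''$ tend to $+\infty$. Then $x\to0$ and $\ee(v)\to0$. In each of
the integrals that occur, move the lines to the abscissa $+\lambda$, with
$\lambda<|\tau|$ small. By~\eqref{eq:phi-shift}, estimate~\eqref{eq:W} remains
valid on the way, away from the only pole $\theta_j=0$. It shows that every
term which still contains an integration tends to $0$.
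By~\eqref{eq:phi-product}, the remaining residue is
$(q;q)_\infty^r/(\tq;\tq)_\infty^r$. Finally, $g\to1$, the terms with
$S\ne\emptyset$ tend to $0$, and $\sum_nC_{n,\emptyset}=1$ because the unit
cubes tile $\R^r$.
\end{proof}

The members of a family $\ff$ have the form
$f_A(q^\alpha\ee(-\beta)t^V;q)$, with $\alpha,\beta\in\Q^r$ and $V$ an integer
matrix. Define the family $\ff^*$ by replacing $(\alpha,\beta)$ by
$(-\beta,\alpha)$ in each member. It is well defined up to contiguity, and
applying the operation four times returns $\ff$.

\begin{corollary}\label{cor:law}
Let $F^*$ be contiguous to $\ff^*$. There is a finite set $\mathcal F$ of sums
contiguous to $\ff$ with the following property. For each $B>0$ there are
constants $K,R$, a nonzero Laurent polynomial $\Lambda$ in $t$ and some
$q^{1/N}$, and functions $\omega_F(\eta,s)$, holomorphic and $O(\exp K|s|)$
for $\eta\in\C^k$, $|\eta|<B$ and $\Re s>R$, such that
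\[
 \Lambda(\ee(s\eta),q)\,F^*(\ee(s\eta);q)
 =\sum_{F\in\mathcal F}\omega_F(\eta,s)\,F(\ee(\eta);\tq)\qquad(\Im s>0).
\]
\end{corollary}
\begin{proof}
Write $F^*=f_A(q^{-\beta}\ee(-\alpha)t^V;q)$, and put
$v=-\alpha\tau-\beta+V\eta$ in~\eqref{eq:formula}. Up to the prefactor, the
left side becomes $F^*(\ee(s\eta);q)$. The Nahm sums on the right become sums
contiguous to $\ff$, evaluated at $(\ee(\eta);\tq)$. The prefactor is
harmless, since
$(\tq;\tq)_\infty/(q;q)_\infty=\sqrt{-is}\,q^{1/24}\tq^{-1/24}$.

We must make sure that the substitution does not land in the polar set of one
of the finitely many functions $I(v+a\tau)$ that occur. We may change
$\alpha$ by an integer vector without changing $F^*$. Take $M$ large, and
choose $\alpha$ so that each $-\alpha_j/M-\beta_j$ is within $1/M$ of
$\frac14$. At $\eta=0$, $\tau=1/M$, all the points $v+a\tau$ lie in the tube.
So all $I(v+a\tau)$ are holomorphic at a generic $(\eta,\tau)$. This choice
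fixes $\mathcal F$, independently of $B$.

Apply Proposition~\ref{prop:cont} with a bound large enough to include unit
polydiscs around these points for $|\eta|<B$, $|\tau|<1$. Since $x$ is
$\tau$-periodic, $P$ takes the same value at all of them. Let $\partial$ be a
partial derivative in $v$, of least order $\mu$, such that $\partial P$ does
not vanish identically after the substitution. Leibniz's rule gives
$\partial(PI)=(\partial P)\,I$ at our points, and $\partial(PI)$ is
$O(\exp K|s|)$ by Cauchy's estimates. Take $\Lambda=s^{-\mu}\partial P$.
\end{proof}

\section{Independence of values}\label{sec:independence}

\subsection{Pad\'e approximation}\label{ss:pade}
We use Carlson's theorem~\cite[\S5.8]{Ti}: a function of exponential type in
a closed half-plane, which decays exponentially along the boundary line,
vanishes identically.

\begin{lemma}\label{lem:pade}
Let $F_1,\dots,F_\delta$ be contiguous sums of a family, linearly independent
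over $\K(t)$, and let $K>0$. There is a nonzero Laurent polynomial $\Delta$
in $t$ and some $q^{1/N}$ with the following property. Let $t_j(s)^{\pm1}$ and
$\psi_i(s)$ be holomorphic and $O(\exp K|s|)$ in some half-plane
$\Re s\ge R$, with the $\psi_i$ not all zero. If
\[
 \sum_i\psi_i(s)\,F_i(t(s);\ee(s))=0\qquad(\Im s>0),
\]
then $\Delta(t(s),\ee(s))$ vanishes identically.
\end{lemma}
\begin{proof}
Put $w=q^{1/N}$ for a suitable $N$, and multiply the $F_i$ by a power of $w$
so that they lie in $w\,\C[t^{\pm1}][[w]]$. Since $n^\top An\ge\sum n_j^2$, the
coefficient of $w^m$ involves only exponents of $t$ of absolute value at most
$C\sqrt m$. The absolute values of its coefficients add up to at most $C^m$.

Let $n$ be a large multiple of $4\delta$, and put $h=n-n/(2\delta)$ and
$a=\lceil C\sqrt n\rceil$. Choose an integer $c$, depending only on $k$,
such that $(2ca+2a+1)^k<\frac32(2ca+1)^k$ for all $a\ge1$. We look for a
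polynomial $\Theta\ne0$, of degree less than $3n/4$ in $w$ and with exponents
of $t$ bounded by $ca$, such that
\[
 \Theta F_i=P_i+O(w^n),\qquad\deg_wP_i<h\qquad(1\le i\le\delta).
\]
There are $\frac34n(2ca+1)^k$ unknowns and at most $\frac12n(2ca+2a+1)^k$
linear conditions, so $\Theta$ exists. Write $P^{(n)}=(P_1,\dots,P_\delta)$.

Given $t(s)$ and $\psi(s)$, consider $g(s)=\sum_i\psi_i(s)P_i(t(s),\ee(s/N))$.
It has exponential type in the half-plane. Where $\Im s>0$, it equals
$\sum_i\psi_i(P_i-\Theta F_i)$, which contains only powers $w^m$ with
$m\ge n$. So for large $n$, as $y\to+\infty$,
\[
 g(R+iy)=O\bigl(\exp(-(2\pi n/N-C_1\sqrt n)y)\bigr),\qquad
 g(R-iy)=O\bigl(\exp((2\pi h/N+C_1\sqrt n)y)\bigr).
\]
Here $C_1$, and the threshold for $n$, depend only on $K$ and the $F_i$. As
$n-h=n/(2\delta)$, there is $n_0$, again depending only on these, such that
the rate of decay exceeds the rate of growth for $n\ge n_0$. Multiplying $g$
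by a suitable $\exp(ibs)$ with $b$ real, we conclude from Carlson's theorem
that $g=0$. Thus $\psi\cdot P^{(n)}=0$ on the curve for all $n\ge n_0$.

The vectors $P^{(n)}$ with $n\ge n_0$ span $\C(t,w)^\delta$. Otherwise a
nonzero polynomial vector $\rho$ would be orthogonal to all of them. Then
$\Theta\sum_i\rho_iF_i=O(w^n)$, so $\sum_i\rho_iF_i=O(w^{n/4})$ for
arbitrarily large $n$, contrary to the independence of the $F_i$. Take for
$\Delta$ the determinant of $\delta$ independent vectors $P^{(n)}$.
\end{proof}

\subsection{Specialization}\label{ss:special}
We first prove Theorem~\ref{thm:A}(1). By Lemma~\ref{lem:elim} with
$u=\epsilon_1,\dots,\epsilon_r$, the shifts of $f_A$ span a space of finite
dimension over $\K(x)$. A nontrivial linear relation with polynomial
coefficients yields a nontrivial one after any substitution of monomials or
of a point: apply a partial derivative of least order that leaves some
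coefficient nonzero after the substitution. Hence $\delta<\infty$ and
$d(t_0)\le\delta$.

Suppose that the contiguous sums $F_1,\dots,F_\delta$ have independent values
at $t_0$. Then they form a basis over $\K(t)$, and
\begin{equation}\label{eq:regular}
 \text{every contiguous sum is $\textstyle\sum_jR_jF_j$ with $R_j\in\K(t)$
 regular at $t_0$.}
\end{equation}
Indeed, write $R_0F=\sum_jR_0R_jF_j$ with polynomial coefficients, and expand
in powers of $t-t_0$. The Taylor coefficients of $F$ and the $F_j$ are
Puiseux series in $q$. Choose $\K$-linear forms $\ell_i$ on Puiseux series
with $\ell_i(F_j(t_0))$ the identity matrix, and apply them coefficientwise.
The matrix $(\ell_i(F_j))$ is invertible over $\K[[t-t_0]]$, so
$R_j\in\K[[t-t_0]]$. This proves~\eqref{eq:regular}.

If now a $\K$-linear combination of contiguous sums vanishes at $t_0$, write
it as $\sum_jR_jF_j$. Then all $R_j(t_0)=0$, so this equality is a relation
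over $\K(t)$ that specializes to the given one.

\subsection{Transformed points}
Regard a point as a function of $\sigma$ through $q^a=\ee(a\sigma)$. By the
definition of $\G$, we can write $t_0=\ee(\eta(\sigma))$ with $\eta$
holomorphic near $\sigma=0$. For large $s$ put
\[
 t_0^*(s)=\ee\bigl(s\,\eta(-1/s)\bigr).
\]
If $t_0=q^\gamma\ee(-\gamma')$, we take $\eta=\gamma\sigma-\gamma'$, and then
$t_0^*(s)=\ee(-\gamma's-\gamma)$.

\begin{lemma}\label{lem:dense}
If $t_0$ is independent, then the coordinates of $t_0^*(s)$ and $\ee(s/N)$
are algebraically independent over $\C$.
\end{lemma}
\begin{proof}
Otherwise take a shortest linear relation between functions $\ee(s\xi_i)$,
where $s=-1/\sigma$ and $\xi_i=m_i\cdot\eta(\sigma)+n_i/N$, with distinct
$(m_i,n_i)\in\Z^{k+1}$. The functions $\ee(\xi_i)$ lie in $\G$, and so are
meromorphic in $\sigma\in\C$. Let $\nu_i$ be their orders at some
$\sigma_0\ne0$. Continuing the relation $p$ times around $\sigma_0$
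multiplies its $i$th term by $\ee(p\nu_is)$. By a Vandermonde argument and
minimality, all $\nu_i$ are equal.

So $\ee(\xi_i-\xi_1)$ has neither zeros nor poles, and is a constant times a
rational power of $q$. That is, $\xi_i-\xi_1=a_i\sigma+b_i$ with $a_i\in\Q$.
Our relation becomes one between the exponentials $\ee(b_is)$, so $b_i=b_j$
for some $i\ne j$. Then $t_0^{m_i-m_j}$ is torsion in $\E$. Hence $m_i=m_j$,
and then $n_i=n_j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:key}
For every family $\ff$ there are a finite set $\mathcal F$ of contiguous sums,
and finitely many equations $t^\ell=\xi$ in $\E$, with $0\ne\ell\in\Z^k$ and
$\xi$ torsion, such that the values of $\mathcal F$ span a space of dimension
$\delta$ over $\K$
\begin{enumerate}
\item at every independent point, and
\item at every torsion point that satisfies none of the equations.
\end{enumerate}
\end{proposition}
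\begin{proof}
Let $F_1^*,\dots,F_{\delta^*}^*$ be a basis, over $\K(t)$, of the span of
the sums contiguous to $\ff^*$, chosen among these sums. Let $\mathcal F$ be
the union of the sets given for them by Corollary~\ref{cor:law}. We claim
that for each $B$ there is a nonzero Laurent polynomial $\Delta_B$ such that
\begin{equation}\label{eq:claim}
 |\eta(0)|<B\quad\text{and}\quad\Delta_B(t_0^*(s),\ee(s))\not\equiv0
 \quad\Longrightarrow\quad
 \dim_\K\langle F(t_0):F\in\mathcal F\rangle\ge\delta^*.
\end{equation}

Suppose that this dimension is $e<\delta^*$. Express the values of
$\mathcal F$ through $e$ of them, and clear denominators. The resulting
relations continue analytically to small $\sigma$ in the upper half-plane.
At $\sigma=-1/s$ their coefficients are polynomials in a fractional power of
$\tq$, so they are bounded for large $s$, whatever their degree. Substitute
$\eta=\eta(-1/s)$ in Corollary~\ref{cor:law}, which is allowed in a
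half-plane depending on $t_0$. Up to a common nonzero factor, the $\delta^*$
functions
\[
 \Lambda_i(t_0^*(s),\ee(s))\,F_i^*(t_0^*(s);\ee(s))
\]
become linear combinations of $e$ functions, with holomorphic coefficients
that are $O(\exp K|s|)$. Cramer's rule gives a nontrivial linear relation
between them, with coefficients $O(\exp\delta^*K|s|)$. Also
$|t_0^*(s)_j^{\pm1}|\le\exp(2\pi B|s|)$. All these exponents depend on $B$ but
not on $t_0$. Lemma~\ref{lem:pade} therefore gives one polynomial $\Delta$,
the same for all $t_0$, such that $\Delta$ or some $\Lambda_i$ vanishes
identically on the curve. This proves~\eqref{eq:claim}, with
$\Delta_B=\Delta\prod_i\Lambda_i$.

At an independent point, Lemma~\ref{lem:dense} and~\eqref{eq:claim} give
$\delta^*\le d(t_0)\le\delta$. Such points exist, for instance
$(2,3,5,\dots)$. So $\delta^*\le\delta$ for every family, and applying this
four times gives $\delta^*=\delta$. Assertion~(1) follows.

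For~(2), write $t_0=q^\gamma\ee(-\gamma')$ with $\gamma\in\Q^k$ and
$\gamma'\in(\Q\cap[0,1))^k$, and take $B=k+1$. View $\Delta_B$ as a
polynomial in $t$ and $w=q^{1/N}$. By Laurent's theorem~\cite{La}, those of
its zeros in $(\C^\times)^{k+1}$ whose coordinates are roots of unity lie in
finitely many sets $\{t^\ell w^n=\zeta\}$, with $(\ell,n)\ne0$ and $\zeta$ a
root of unity. Suppose that $\Delta_B$ vanishes on the curve
$(\ee(-\gamma's-\gamma),\ee(s/N))$. Every rational $s$ gives such a zero.
Each of the sets either contains the curve or meets it for a discrete set of
$s$, so one of them contains it. This means that $\ell\cdot\gamma'=n/N$ and
$\ee(-\ell\cdot\gamma)=\zeta$. Hence $\ell\ne0$, and the class of
$t_0^\ell$ in $\E$ is a torsion element determined by $(\ell,n,\zeta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ss:proofA}
Part~(1) was proved in~\S\ref{ss:special}, and part~(2) is contained in
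Proposition~\ref{prop:key}(1). For~(3), note that an equation $t^\ell=\xi$,
with $\ell\neq0$ and $\xi$ torsion, defines a finite union of torsion cosets
with $k-1$ parameters. To see this, change coordinates by an element of
$\mathrm{GL}_k(\Z)$ so that $\ell$ is a multiple of $\epsilon_1$. By
induction, every point is the image of an independent point under the
parametrization of some torsion coset.

We show that every sporadic point $t_0$ satisfies one of the equations of
Proposition~\ref{prop:key}. Choose a torsion coset $Z$ in which $t_0$ is the
image of an independent point. Substituting its parametrization into $\ff$
gives a family whose generic dimension is $d(t_0)$, by~(2). By~(1), all
points of $Z$ are sporadic. So each torsion point of $Z$ satisfies one of the
equations. If none of them held identically on $Z$, then each would pull back
to an impossible equation or to one with nonzero exponent vector. Choose an
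integer vector $m$ orthogonal to none of these exponent vectors. For a large
prime $p$, the torsion point $\ee(m/p)$ would violate all the equations.
Hence one equation holds on all of $Z$, and in particular at $t_0$.

Now use induction on $k$, the case $k=0$ being trivial. If $e\ge\delta$, the
set $\{d\le e\}$ is all of $\E^k$. If $e<\delta$, it is contained in finitely
many torsion cosets with $k-1$ parameters. Its intersection with each is the
image of the corresponding set for the restricted family, and is therefore a
finite union of torsion cosets.\qed

\section{Multisums and partition identities}

\subsection{Reduction to Nahm sums}
The splitting of summation variables used below is familiar from the
knots--quivers correspondence~\cite{KRSS}.

\begin{lemma}\label{lem:reduce}
Let $G_1,\dots,G_m$ be multisums, and let $d$ be a common multiple of all
their $d_j$. After renaming $q^d$ as $q$, there is a product $\Pi\ne0$ of
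finitely many factors $(z;q)_\infty$, with $z$ a monomial, such that $\Pi$ and
all $\Pi G_i$ are $\K[t^{\pm1}]$-linear combinations of the members of a
family.
\end{lemma}
\begin{proof}
We calculate with small independent variables $y_i,z_j$, and substitute the
monomials at the end. If $Q$ is positive on the orthant, subdivide the orthant
into rational simplicial cones so small that the associated bilinear form is
positive on every pair of generators of a cone. The lattice points in the
relative interior of a cone form finitely many translates of a free monoid.
So we may assume that $Q$ has nonnegative coefficients.

Next, restrict the summation variables to residue classes modulo a suitable
multiple of $d$. All Pochhammer symbols then split into symbols of base
$q^d$, and after renaming the base we have $Q(n)=n^\top An/2$ with $A$
integral. Insert the factors $(q)_{n_i}/(q)_{n_i}$. Write each Pochhammer
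symbol, other than these new denominators, as
$(z;q)_L=(z;q)_\infty/(zq^L;q)_\infty$, and expand the products that depend
on $n$ by Euler's formulas
\[
 \frac1{(z;q)_\infty}=\sum_{n\ge0}\frac{z^n}{(q)_n},\qquad
 (z;q)_\infty=\sum_{n\ge0}\frac{q^{n^2/2}(-q^{-1/2}z)^n}{(q)_n}.
\]
Up to infinite products, we obtain sums $f_A$ in which $A$ has entries in
$\N$ but may have zeros on its diagonal.

If $A_{jj}=0$, summing over $n_j$ gives $(x_j;q)_L/(x_j;q)_\infty$ with
$L=\sum_iA_{ij}n_i$. The numerator is a product of symbols
$(x_jq^{L'};q)_{n_i}$, where the $L'$ are linear forms with coefficients in
$\N$. Remove these one at a time by means of
\[
 \frac{(z;q)_n}{(q)_n}=\sum_{a+b=n}\frac{(-z)^aq^{a(a-1)/2}}{(q)_a(q)_b},
 \qquad(z';q)_{a+b}=(z';q)_a\,(z'q^a;q)_b.
\]
A variable that carries $p$ such symbols is replaced by two that carry $p-1$
each, so the process stops. The variable $a$ has a positive diagonal entry,
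while $b$ inherits the diagonal entry and the argument of $n$. The number of
zeros on the diagonal has thus dropped by one, and we repeat until none is
left.

Let $\Pi$ be the product of all the infinite products in the denominators.
Those of their arguments that do not involve $t$ have positive exponents of
$q$, by our assumption on multisums, so $\Pi\ne0$. All infinite products
that remain after multiplying by $\Pi$ are Nahm sums, by Euler's second
formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{ss:proofB}
Renaming $q^d$ as $q$ does not affect the statement. Take $\Pi$ and a family
$\ff$ from Lemma~\ref{lem:reduce}, and $\mathcal F$ from
Proposition~\ref{prop:key}. Fix contiguous sums $F_1,\dots,F_\delta$ that
form a basis over $\K(t)$. Let $D\in\K[t]$ be a common denominator for the
coordinates, in this basis, of $\Pi$, the $\Pi G_i$ and the elements of
$\mathcal F$. At every point covered by Proposition~\ref{prop:key} where
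$D\ne0$, the values $F_j(t_0)$ are linearly independent. Note also that $\Pi$
vanishes only on the solutions of finitely many equations $t^\ell=\xi$ in
$\E$, with $\ell\ne0$ and $\xi$ torsion.

If $k=1$, every point is independent or torsion. Excluding in addition the
zeros of a nonzero maximal minor of the coordinate matrix of the $\Pi G_i$
proves~(2).

For~(1), put $\mathcal B=\K[t^{\pm1},1/D][F_1,\dots,F_\delta]$. Let $t_0$ be
independent with $D(t_0)\ne0$, and let $\mathfrak m$ be the ideal generated
by the coordinates of $t-t_0$. We claim that evaluation at $t_0$ is injective
on $\mathcal B/\mathfrak m\mathcal B$. The products of at most $n$ contiguous
sums are the contiguous sums of another family, for which $t_0$ is
non-sporadic by Theorem~\ref{thm:A}(2). By~\eqref{eq:regular} for that family,
an element of $\mathcal B$ that vanishes at $t_0$ is a combination of such
products, with coefficients in $\K(t)$ that are regular and vanish at $t_0$.
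By~\eqref{eq:regular} for $\ff$, these products lie in the localization of
$\mathcal B$ at $t_0$. This proves the claim. As $\Pi(t_0)\ne0$, it also
holds for $\mathcal B'=\mathcal B[1/\Pi]$.

The algebra $\mathcal B'$ is finitely generated over its subring
$\mathcal R=\K[t^{\pm1},1/D][G_1,\dots,G_m]$, which is a polynomial ring in
the $G_i$. By generic freeness, there is a nonzero $E\in\mathcal R$ such that
$\mathcal B'[1/E]$ is a nonzero free module over $\mathcal R[1/E]$. Whenever
$E$ is nonzero modulo $\mathfrak m$, the polynomial ring
$\mathcal R/\mathfrak m\mathcal R$ therefore embeds in
$\mathcal B'/\mathfrak m\mathcal B'$. This says that the $G_i(t_0)$ are
algebraically independent. It remains to multiply $D$ by the numerator of a
nonzero coefficient of $E$.\qed

\subsection{Partition languages}\label{ss:languages}
In~\cite{Ba}, a partition is encoded by its boundary word in the letters $R$
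and $U$, subject to $RU=qUR$, and its size is the area of that word. Consider
a finite sum of products of words and of stars
\[
 (yw)^*,\qquad(yw+y'w')^*.
\]
Here $y,y'$ are monomial weights with nonnegative exponents of $q$, the words
$w,w'$ do not commute, and each product begins with $R$ and ends with $U$.
The languages $R(U+RR)^*U$, $R(R+UR)^*U$ and $R(R+UR^2)^*U$, of odd, distinct
and gap-two partitions, have this form.

We may order the two words so that $ww'=q^cw'w$ with $c>0$. The $q$-binomial
theorem then gives
\[
 (yw+y'w')^*=\sum_{a,b\ge0}\frac{(q^c;q^c)_{a+b}}{(q^c;q^c)_a(q^c;q^c)_b}\,
 (y'w')^a(yw)^b.
\]
The area of a word $u_0w_1^{n_1}u_1\cdots w_p^{n_p}u_p$ is a quadratic
polynomial in $n$ with nonnegative coefficients. The term $n_i^2$ is absent
only if $w_i$ is a power of one letter, and then the coefficient of $n_i$ is
positive. So the generating function is a combination of multisums with
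monomial coefficients, as is every periodic product. Theorems~\ref{thm:A}
and~\ref{thm:B} therefore apply to identities between these weighted
languages and products, with weights specialized to elements of $\G$, such as
$2$ or $1+q$.

We return to the function $G$ of~\S\ref{sec:teaser}.

\begin{corollary}\label{cor:RR}
Let $\mathcal C$ be the $\K$-span of all multisums without parameters.
\begin{enumerate}
\item If $t_0\in\G$ is not of the form $\zeta q^a$, then $G(t_0)$ and
  $G(qt_0)$ are linearly independent over $\K$ modulo $\mathcal C$.
\item For each finite-dimensional subspace $\mathcal C_0\subset\mathcal C$,
  they are linearly dependent modulo $\mathcal C_0$ for only finitely many
  classes $t_0\in\E$.
\end{enumerate}
\end{corollary}
\begin{proof}
In a multisum without parameters we may take all $d_j=1$, because
$(z;q^d)_L=\prod_{y^d=z}(y;q)_L$. So Lemma~\ref{lem:reduce} applies to
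$\mathcal C_0$ without change of base, and gives a product $\Pi$ and finitely
many Nahm sums without parameters. Add $\Pi G(t)$ to these to form a family.
Every contiguous sum is a $\K[t^{\pm1}]$-linear combination of $\Pi G(t)$,
$\Pi G(qt)$ and a $\K$-basis of the span of the contiguous sums without
parameters. These series are independent over $\K(t)$, by the calculation
in~\S\ref{sec:teaser}. Their values are therefore independent at every
non-sporadic point. Now apply Theorem~\ref{thm:A}(2) and~(3).
\end{proof}

In particular, if each part of a gap-two partition may take any of $c\ge2$
colours, then the generating function is not a linear combination of periodic
products, of any moduli.

Two questions remain open here. The proof does not cover all the regular
languages of~\cite{Ba}, since it uses that $\ff^*$ is again a family of Nahm
sums, and we have no such description of the transform of a general transfer
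matrix. Nor have we determined the sporadic cosets of any particular family;
even for $G$ and the Rogers--Ramanujan products, we prove only that there are
finitely many.

\end{document}
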